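\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{mainquestion}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\gkdim}{GKdim}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kos}{Kos}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\FP}{\mathrm{FP}}

\begin{document}

\title[Noetherian connected Hopf algebras]{The structure of noetherian connected Hopf algebras in positive characteristic}
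\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a noetherian connected Hopf algebra over a field of positive characteristic is free over a central polynomial coideal subalgebra in finitely many variables, and that its fibre at the counit has a finite dimensional primitive space. No grading or growth condition is assumed. In the cocommutative case the fibre is finite dimensional. Thus a cocommutative connected Hopf algebra is noetherian exactly when it is a finite module over a central polynomial Hopf subalgebra in finitely many variables. The main step holds in every characteristic: if an enveloping algebra is noetherian, then all divided powers of the adjoint module are finitely generated. In characteristic $0$ this removes one of the three cases to which Mathieu has reduced the Sierra--Walton conjecture.
\end{abstract}

\maketitle

\section*{Introduction}

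A Hopf algebra is \emph{connected} if its coradical is one-dimensional. In characteristic $0$, connected Hopf algebras of finite Gelfand--Kirillov dimension (GK dimension) are noetherian. Zhou, Shen and Lu \cite{ZSL} proved this over an arbitrary field of characteristic $0$, extending work of Zhuang, and showed that the graded ones are iterated Hopf Ore extensions. They also recalled the open converse \cite[Question K]{BG}: does a noetherian connected Hopf algebra have finite GK dimension?

This question contains an old problem of Amayo and Stewart \cite{AS}, open in every characteristic: can an infinite dimensional Lie algebra have a noetherian enveloping algebra? Sierra and Walton \cite{SW} excluded the Witt algebra and conjectured that the answer is always negative. In characteristic $0$ the conjecture is known for Krichever--Novikov algebras \cite{Bu}, and for simple and perfect $\mathbb{Z}^n$-graded Lie algebras \cite{AM,Mat}. Over perfect fields of positive characteristic, Summerfield and Topley \cite{ST} proved it for restricted Lie algebras, and for $\mathbb{N}$-graded Lie algebras of polylogarithmic growth with finite dimensional degree zero part. For general connected Hopf algebras it is known that noetherian implies affine \cite{JZ}.

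We study the question in positive characteristic, with no grading and no bound on growth. Write $P(H)$ for the primitive space of $H$, and $C^+$ for the kernel of the counit on a subalgebra $C$.

\begin{maintheorem}[Theorem \ref{structure}]\label{A}
Assume that $k$ has characteristic $p>0$. Let $H$ be a noetherian connected Hopf algebra. Then $H$ has a central left coideal subalgebra $C$ such that:
\begin{enumerate}
\item $C$ is a polynomial algebra in finitely many variables;
\item $\overline H=H/C^+H$ is a connected Hopf algebra with $\dim P(\overline H)<\infty$;
\item $H\cong C\otimes\overline H$ as left $C$-modules and right $\overline H$-comodules.
\end{enumerate}
\end{maintheorem}

In characteristic $p$ the cocommutative connected Hopf algebras include enveloping algebras, restricted enveloping algebras, and distribution algebras of connected formal groups of any height. For this class the answer is complete.

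\begin{maintheorem}[Theorem \ref{cocommutative}]\label{B}
Assume that $k$ has characteristic $p>0$. A cocommutative connected Hopf algebra $H$ is noetherian if and only if it is free of finite rank over a central Hopf subalgebra which is a polynomial algebra in finitely many variables. The number of variables is then $\gkdim H$.
\end{maintheorem}

So the large centre that Zassenhaus \cite{Za} found for finite dimensional modular Lie algebras is the only source of noetherianity in this class. Along the way we show that $U(\g)$ is noetherian only if $\dim\g<\infty$, and that a restricted enveloping algebra $u(L)$ is noetherian if and only if $L$ is generated by a finite dimensional Lie subalgebra. Both theorems rest on the following result, in a slightly more general form. Here $\Gamma^n\g$ is the module of symmetric tensors in $\g^{\otimes n}$.

\begin{maintheorem}[Theorem \ref{divided}]\label{C}
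Let $\g$ be a Lie algebra over any field. If $U(\g)$ is noetherian, then $\Gamma^n\g$ is a finitely generated $U(\g)$-module for every $n$.
\end{maintheorem}

We fall short of a full answer in two respects. First, Question K and the Sierra--Walton conjecture remain open in characteristic $0$. There Theorem \ref{C} only excludes one of the three types of possible counterexample isolated by Mathieu \cite{Mat}; see Corollary \ref{typeC}. Second, for Hopf algebras that are not cocommutative, Theorem \ref{A} reduces the problem in characteristic $p$ to the following question, which we do not settle.

\begin{mainquestion}
Is every noetherian connected Hopf algebra in positive characteristic with a finite dimensional primitive space finite dimensional?
\end{mainquestion}

Here is the idea of the proof of Theorem \ref{C}. We form the universal module $A$ on which the generic element of $\g$ acts as zero. It carries a Weil complex with two differentials. The Chevalley--Eilenberg homology of $A$ in degree zero is $\bigoplus_n\Gamma^n\g$. The Koszul homology of $A$ involves infinitely many variables, but a technical result (Proposition \ref{koszul}) shows that it is finitely generated in each weight. Comparing the two gives Theorem \ref{C} by induction on $n$. In characteristic $p$ the module $\Gamma^p\g$ has a trivial quotient as large as $\g$, so $\g$ must be finite dimensional.

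The Weil complex is classical \cite{Ca}. Its version with stable coefficients, which we use, is due to Rangipour and S\"utl\"u \cite{RS}. Our induction is modelled on transgression of invariant polynomials, as in \cite{Ca,Ko}. Proposition \ref{koszul} is similar in spirit to the bounds of Ananyan and Hochster \cite{AH}, which are independent of the number of variables, but its proof is elementary.

Section 1 collects facts on divided powers. Section 2 introduces the Weil complex and proves Theorem \ref{C}. Section 3 proves Theorems \ref{A} and \ref{B}. The proof of Proposition \ref{koszul} is given in Section 4.

All vector spaces and tensor products are over a field $k$. A connected Hopf algebra has a bijective antipode, so it is left noetherian if and only if it is right noetherian. A module is of type $\FP_\infty$ if it has a resolution by finitely generated free modules.

\section{Divided powers and the Koszul complex}

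This section fixes notation and records two standard exactness statements, valid in every characteristic.

Let $X$ be a vector space with basis $\{e_i\}$. Let $\Gamma^nX$ be the space of symmetric tensors in $X^{\otimes n}$. For a multi-index $a$, let $e^{(a)}$ be the sum of the distinct tensor monomials containing each $e_i$ exactly $a_i$ times. These elements form a basis of $\Gamma X=\bigoplus_n\Gamma^nX$, which is a commutative algebra under the shuffle product. One has $\Gamma(X\oplus Y)=\Gamma X\otimes\Gamma Y$.

Let $D_i$ be the operator on $\Gamma X$ that lowers $a_i$ by one, and kills $e^{(a)}$ if $a_i=0$. The $D_i$ are commuting derivations. The map $s\mapsto\sum_ie_i\otimes D_is$ is the inclusion $\Gamma^nX\subseteq X\otimes\Gamma^{n-1}X$, so it does not depend on the basis.

\begin{definition}
A \emph{$\Gamma X$-comodule} is a graded vector space $M=\bigoplus_{m\geq0}M_m$ with a linear map
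\[
M\to X\otimes M,\qquad v\mapsto\sum\nolimits_ie_i\otimes D_iv,
\]
called the \emph{coaction}, such that the operators $D_i$ commute and have degree $-1$. Its \emph{Koszul complex} is
\[
\Kos(M)=\Lambda X\otimes M,\qquad \delta=\sum\nolimits_i\epsilon_{e_i}\otimes D_i,
\]
where $\epsilon_x$ is left exterior multiplication by $x$.
\end{definition}

We give $\Lambda^qX\otimes M_m$ the \emph{weight} $q+m$. The differential preserves weight, and the part $\Kos(M)_w$ of weight $w$ is a bounded complex. Put $K(X)=\Kos(\Gamma X)$. This is a differential graded algebra, and $K(X\oplus Y)=K(X)\otimes K(Y)$.

\begin{lemma}\label{acyclic}
The complex $K(X)_w$ is acyclic for every $w\geq1$.
\end{lemma}

\begin{proof}
If $X=ke$, then $\delta$ sends $e^{(w)}$ to $e\otimes e^{(w-1)}$. The general case follows from the K\"unneth formula and passage to direct limits.
\end{proof}

\begin{lemma}\label{resolution}
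Let $M$ be a $\Gamma X$-comodule and $m\geq0$. Then $M_m$ is quasi-isomorphic to a bounded complex that has a finite filtration with quotients
\[
\Gamma^jX\otimes\Kos(M)_{m-j},\qquad 0\leq j\leq m.
\]
The complex, the filtration and the quasi-isomorphism are built from the coactions of $M$ and $\Gamma X$, without reference to a basis.
\end{lemma}

\begin{proof}
Make $\Gamma X\otimes M$ a comodule through the operators $1\otimes D_i-D_i\otimes1$, and consider $\Kos(\Gamma X\otimes M)$. The degree in $\Gamma X$ gives an increasing filtration by subcomplexes. In weight $m$ its quotients are the stated ones.

Define $\Theta(s\otimes v)=\sum_ase^{(a)}\otimes D^av$. This is an automorphism of $\Gamma X\otimes M$, since it is the identity plus terms of lower degree in $M$. The Leibniz rule gives
\[
(1\otimes D_i-D_i\otimes1)\,\Theta=-\Theta\,(D_i\otimes1).
\]
So, up to the sign of the differential, $\Theta$ identifies $K(X)\otimes M$ with $\Kos(\Gamma X\otimes M)$. By Lemma \ref{acyclic}, the map $v\mapsto\Theta(1\otimes v)$ is a quasi-isomorphism. Its component in $\Gamma^jX\otimes M$ is the $j$-fold iterate of the coaction.
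\end{proof}

\section{The Weil complex and the adjoint module}

In this section $\g$ is a Lie algebra with basis $\{e_i\}$, and $U=U(\g)$. The characteristic is arbitrary unless stated otherwise.

\begin{definition}
Let $M$ be a $\Gamma\g$-comodule in which each $M_m$ is a $\g$-module and the coaction $M\to\g\otimes M$ is $\g$-linear. Put
\[
\tau(v)=\sum\nolimits_ie_i\cdot D_iv.
\]
We call $M$ \emph{stable} if $\tau=0$.
\end{definition}

The operator $\tau$ is $\g$-linear, being a composite of $\g$-linear maps. Let $\iota_j$ be contraction of $\Lambda\g$ with the $j$-th dual basis vector. Let $\theta_y$ be the diagonal action of $y\in\g$ on $\Lambda\g\otimes M$. The Chevalley--Eilenberg differential, which computes $H_*(\g,M)$, has the form
\[
\partial=\partial_\Lambda\otimes1-\sum\nolimits_j\iota_j\otimes e_j .
\]
It satisfies Cartan's formula $\partial\epsilon_y+\epsilon_y\partial=-\theta_y$. The next identity is from \cite{RS}. We give the computation to show that it holds in any dimension and characteristic.

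\begin{lemma}\label{weil}
One has $\partial\delta+\delta\partial=-1\otimes\tau$ on $\Lambda\g\otimes M$.
\end{lemma}

\begin{proof}
Cartan's formula gives
\[
\partial\delta+\delta\partial=-\sum_i\theta_{e_i}D_i-\sum_{i,j}\epsilon_{e_i}\iota_j\otimes[D_i,e_j].
\]
Linearity of the coaction means that $\sum_ie_i\otimes[D_i,y]=\sum_l[y,e_l]\otimes D_l$ for $y\in\g$. Hence
\[
-\sum_{i,j}\epsilon_{e_i}\iota_j\otimes[D_i,e_j]=\sum_{j,l}\epsilon_{[e_l,e_j]}\iota_j\otimes D_l=\sum_l\ad e_l\otimes D_l .
\]
Also $\sum_i\theta_{e_i}D_i=\sum_i\ad e_i\otimes D_i+1\otimes\tau$. The result follows.
\end{proof}

For stable $M$ we therefore get a complex $W(M)=(\Lambda\g\otimes M,\partial+\delta)$, the \emph{Weil complex}. We place $\Lambda^q\g\otimes M_m$ in degree $2m+q$, so that both differentials have degree $-1$. Each degree involves only finitely many pairs $(q,m)$.

The comodule $\Gamma\g$, with the adjoint action, is stable. Indeed, $\tau(s)$ is a sum of terms in each of which two tensor factors of $s$ are bracketed. The tensor $s$ is symmetric in those two factors, and the bracket kills $\Gamma^2\g$.

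Now let $R$ be a left noetherian algebra and $U\to R$ an algebra homomorphism. On $R\otimes\Gamma\g$ we have left multiplication by $R$, the operators $D_i$, and the $\g$-action
\[
y\cdot(r\otimes s)=-ry\otimes s+r\otimes y\cdot s .
\]
The coaction is $\g$-linear. Since $\Gamma\g$ is stable, $\tau=-\xi$, where
\begin{equation}\label{xi}
\xi(r\otimes s)=\sum\nolimits_ire_i\otimes D_is .
\end{equation}
The operator $\xi$ commutes with $R$, with $\g$ and with the $D_i$. Hence
\[
A=(R\otimes\Gamma\g)/\xi(R\otimes\Gamma\g)
\]
is a stable comodule, and all of its structure is left $R$-linear. The image of $\xi=-\tau$ lies in $\g\cdot(R\otimes\Gamma\g)$. Therefore
\begin{equation}\label{H0}
H_0(\g,A_n)=R\otimes_U\Gamma^n\g .
\end{equation}

\begin{proposition}\label{koszul}
For every $w\geq0$, the homology of $\Kos(A)_w$ is a finitely generated left $R$-module.
\end{proposition}

The proof does not use the Lie bracket, and is postponed to Section 4.

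\begin{proposition}\label{step}
Let $n\geq1$. Suppose that $\Gamma^j\g$ is a $U$-module of type $\FP_\infty$ for every $j<n$. Then $R\otimes_U\Gamma^n\g$ is a finitely generated left $R$-module.
\end{proposition}

\begin{proof}
We first show that $H_q(\g,A_m)$ is finitely generated over $R$ for all $q$ and all $m<n$.

Let $B$ be a homology module of some $\Kos(A)_w$. It has commuting actions of $R$ and $\g$, and it is finitely generated over $R$ by Proposition \ref{koszul}. Make it a right $U$-module by $b\,y=-y\cdot b$. Then
\[
H_q(\g,\Gamma^j\g\otimes B)\cong\Tor^U_q(B,\Gamma^j\g).
\]
For $j<n$ we may compute this with a resolution of $\Gamma^j\g$ by finitely generated free modules. It is then a subquotient of a finite direct sum of copies of $B$, so it is finitely generated over $R$.

It follows that, for $j\leq m<n$, the bounded complex $\Gamma^j\g\otimes\Kos(A)_{m-j}$ has finitely generated $\g$-hyperhomology in each degree. All the maps in Lemma \ref{resolution} are linear over $R$ and $\g$. That lemma now shows that every $H_q(\g,A_m)$ is finitely generated.

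Next, filter $W(A)$ by weight. The differential $\delta$ preserves weight and $\partial$ lowers it. So Proposition \ref{koszul} shows that each homology module of $W(A)$ is finitely generated over $R$.

Finally, filter $W(A)$ by the degree $m$ in $A$. This gives a spectral sequence of left $R$-modules
\[
E^1_{m,q}=H_q(\g,A_m)\ \Longrightarrow\ H_{2m+q}(W(A)),\qquad d^r\colon E^r_{m,q}\to E^r_{m-r,\,q+2r-1}.
\]
No differential arrives at $E^r_{n,0}$. Thus there is a chain
\[
E^1_{n,0}\supseteq E^2_{n,0}\supseteq\cdots\supseteq E^{n+1}_{n,0}=E^\infty_{n,0}.
\]
Its $r$-th quotient embeds in a subquotient of $H_{2r-1}(\g,A_{n-r})$. Its last term is a subquotient of $H_{2n}(W(A))$. All these modules are finitely generated, so $E^1_{n,0}$ is finitely generated. Now apply \eqref{H0}.
\end{proof}

Theorem \ref{C} is the case $I=0$ of the first part of the next result.

\begin{theorem}\label{divided}
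Let $I$ be an ideal of $U$ that annihilates every $\Gamma^n\g$. Suppose that $R=U/I$ is left noetherian, and is of type $\FP_\infty$ as a left $U$-module.
\begin{enumerate}
\item Every $\Gamma^n\g$ is a finitely generated $U$-module.
\item If $k$ has characteristic $p>0$, then $\g$ is finite dimensional.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) A finitely generated $R$-module has a resolution by finite direct sums of copies of $R$, so it is of type $\FP_\infty$ over $U$. Also $R\otimes_U\Gamma^n\g=\Gamma^n\g$. The claim follows from Proposition \ref{step} by induction on $n$, starting with $\Gamma^0\g=k$.

(2) Let $\lambda\in\g^*$, $y\in\g$ and $s\in\Gamma^p\g$. Since $s$ is symmetric, $\lambda^{\otimes p}(y\cdot s)$ is a sum of $p$ equal terms, so it is zero. Thus $\lambda^{\otimes p}$ factors through $H_0(\g,\Gamma^p\g)$. Letting $\lambda$ run over the coordinate functions of the basis, we see that the tensors $e_i^{\otimes p}$ are linearly independent in $H_0(\g,\Gamma^p\g)$. This space is finite dimensional by (1).
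\end{proof}

\begin{corollary}\label{typeC}
Let $k$ have characteristic $0$ and let $U(\g)$ be noetherian. Then only finitely many ideals $\mathfrak m$ of $\g$ have a finite dimensional simple quotient $\g/\mathfrak m$.
\end{corollary}

\begin{proof}
If $\mathfrak m_1,\dots,\mathfrak m_r$ are distinct such ideals, then $\g$ maps onto $\bigoplus_i\g/\mathfrak m_i$. The Killing forms of the summands give $r$ linearly independent invariant functionals on $\Gamma^2\g$. Hence $r\leq\dim H_0(\g,\Gamma^2\g)$, which is finite by Theorem \ref{divided}.
\end{proof}

\begin{remark}
Mathieu \cite{Mat} reduces the Sierra--Walton conjecture to just-infinite Lie algebras of three types: simple, residually nilpotent, and perfect residually semisimple. An algebra of the third type has infinitely many ideals as in Corollary \ref{typeC}, so only the first two types remain.
\end{remark}

\section{The structure of noetherian connected Hopf algebras}

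From now until the end of this section, $k$ has characteristic $p>0$. We write $\{H_{(n)}\}_{n\geq0}$ for the coradical filtration of $H$, and use Sweedler's notation $\Delta(h)=h_1\otimes h_2$. Recall that a connected bialgebra is a Hopf algebra. We quote the following facts on coideal subalgebras.

\begin{lemma}[Masuoka {\cite[Section 1]{Mas}}]\label{masuoka}
Let $H$ be a connected Hopf algebra and $C$ a left coideal subalgebra. Let $\pi\colon H\to\overline H=H/C^+H$ be the quotient map, and put $\rho=(\id\otimes\pi)\Delta$. Then:
\begin{enumerate}
\item $H$ is free as a left and as a right $C$-module;
\item $C=\{h\in H\mid\rho(h)=h\otimes\pi(1)\}$;
\item there is a right $\overline H$-colinear map $\gamma\colon\overline H\to H$ with $\gamma(\pi(1))=1$, such that $c\otimes a\mapsto c\gamma(a)$ is a bijection $C\otimes\overline H\to H$. \hfill$\Box$
\end{enumerate}
\end{lemma}

Suppose that $H$ is noetherian. By (1), its Hopf subalgebras are noetherian. By (2), $C$ is determined by the right ideal $C^+H$, so $H$ has the ascending chain condition on left coideal subalgebras. In particular, $H$ is generated as an algebra by some $H_{(m)}$.

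The space $P(H)$ is a restricted Lie algebra, and the subalgebra it generates is $u(P(H))$; see \cite[Sections 5.3 and 5.5]{Mo}. So we begin with restricted enveloping algebras.

\begin{proposition}\label{restricted}
Let $L$ be a restricted Lie algebra. Then $u(L)$ is noetherian if and only if $L$ is generated, as a restricted Lie algebra, by a finite dimensional Lie subalgebra. In that case the centre $Z(L)$ has finite codimension in $L$.
\end{proposition}

\begin{proof}
If $L$ is generated by a finite dimensional Lie subalgebra $\g$, then $u(L)$ is a quotient of the noetherian algebra $U(\g)$.

Conversely, let $R=u(L)$ be noetherian. By the ascending chain condition on Hopf subalgebras, $L$ is generated as a restricted Lie algebra by a finite dimensional subspace $V$. Let $\g$ be the Lie subalgebra generated by $V$, with basis $\{e_i\}$, and put $U=U(\g)$. We check the hypotheses of Theorem \ref{divided} for the surjection $U\to R$. Let $I$ be its kernel.

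Let $G\subseteq U$ be the span of the elements $e_i^{p^j}$. This is the universal $p$-envelope of $\g$ \cite[Section 2.5]{SF}. It is a restricted Lie algebra with $[G,G]\subseteq\g$ and $U=u(G)$. Let $\z$ be the kernel of the surjection $G\to L$. Then $I=U\z$. Since $[\z,\g]\subseteq\z\cap\g=0$, the elements of $\z$ are central in $U$. They are also primitive, so they act as zero on every tensor power of $\g$. Thus $I$ annihilates every $\Gamma^n\g$.

We claim that $Z=u(\z)$ is a polynomial algebra. A nonzero element of $G$ has degree $p^j$ in the Poincar\'e--Birkhoff--Witt filtration, for some $j$. Its symbol in $S(\g)$ is a linear combination of the $e_i^{p^j}$. Let $W_j$ be the space of symbols of degree $p^j$ of elements of $\z$, and put $W_{-1}=0$. The $p$-th power map sends linearly independent subsets of $W_j$ to linearly independent subsets of $W_{j+1}$.

Choose elements $z_\alpha\in\z$ whose symbols give, for each $j$, a basis of $W_j$ modulo the span of the $p$-th powers of $W_{j-1}$. Then the symbols of the elements $z_\alpha^{p^l}$, $l\geq0$, form a basis of $\bigoplus_jW_j$. So these elements form a basis of $\z$. By the restricted Poincar\'e--Birkhoff--Witt theorem, $Z$ is the polynomial algebra on the $z_\alpha$, and $U$ is free over $Z$.

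Next we show that there are only finitely many $z_\alpha$. As $Z$ is central, $IU^+=U^+I$. By freeness,
\[
I/IU^+\cong k\otimes_UI\cong Z^+/(Z^+)^2 .
\]
So $I/IU^+$ is a trivial module whose dimension is the number of the $z_\alpha$. It is a submodule of the left $R$-module $U^+/IU^+$, which is generated by $V$. Hence it is finitely generated, and therefore finite dimensional.

The Koszul complex of the $z_\alpha$ is now a finite free resolution of $R=U\otimes_Zk$ over $U$. By Theorem \ref{divided}, $\g$ is finite dimensional.

For the last assertion, note that $[L,L]\subseteq\g$. The kernel of the map $L\to\Hom(V,\g)$, $x\mapsto[x,-]$, is $Z(L)$, and the target is finite dimensional.
\end{proof}

\begin{lemma}\label{central}
Let $H$ be a noetherian connected Hopf algebra with $\dim P(H)=\infty$. Then $P(H)$ contains an element that is central in $H$ and transcendental over $k$.
\end{lemma}

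\begin{proof}
Put $L=P(H)$. By Proposition \ref{restricted}, $Z(L)$ is infinite dimensional. The commutative Hopf algebra $u(Z(L))$ is generated by finitely many elements of $Z(L)$, by the ascending chain condition. It is infinite dimensional, so one of these generators, say $x$, is transcendental.

For $n\geq1$, the iterated reduced comultiplication embeds $H_{(n)}/H_{(n-1)}$ in $L^{\otimes n}$. Since $x$ is primitive, this embedding intertwines $\ad x$ with its diagonal action on $L^{\otimes n}$, which is zero. Hence $(\ad x)H_{(n)}\subseteq H_{(n-1)}$.

Let $H_{(m)}$ generate $H$, and let $q>m$ be a power of $p$. The derivation $\ad(x^q)=(\ad x)^q$ kills $H_{(m)}$. So $x^q$ is central, and it is primitive and transcendental.
\end{proof}

The next lemma lifts such an element from a quotient. It does not require cocommutativity. This is the reason for working with coideal subalgebras rather than Hopf subalgebras.

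\begin{lemma}\label{lift}
Let $H$ be a noetherian connected Hopf algebra and $C$ a central left coideal subalgebra. Suppose that the Hopf algebra $\overline H=H/C^+H$ has a central transcendental primitive element $z$. Then there is a central element $t\in H$ such that $C[t]$ is a left coideal subalgebra and a polynomial ring over $C$.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{masuoka}. Here $\rho$ is an algebra homomorphism. Put $y=\gamma(z)$, so that $\rho(y)=y\otimes1+1\otimes z$, and let $D=\ad y$. As $z$ is central,
\[
\rho(Dh)=D(h_1)\otimes\pi(h_2),\qquad h\in H.
\]
Define $\varphi(h)=D(h_1)S(h_2)$. Then
\[
\rho(\varphi(h))=D(h_1)S(h_4)\otimes\pi\big(h_2S(h_3)\big)=\varphi(h)\otimes1,
\]
so $\varphi$ takes values in $C$.

We have $D=\varphi*\id$, where $*$ is convolution. The derivation $D$ kills $C$, because $C$ is central. Induction gives $D^n=\varphi^{*n}*\id$. Since $\varphi(1)=0$, the map $\varphi^{*n}$ vanishes on $H_{(n-1)}$, and so does $D^n$.

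Let $H_{(m)}$ generate $H$, and let $q>m$ be a power of $p$. Then the derivation $\ad(y^q)=D^q$ is zero, so $t=y^q$ is central. Moreover
\[
\rho(t)=t\otimes1+1\otimes w,
\]
where $w=z^q$ is primitive and transcendental. For $c\in C$, the term of $\rho(ct^N)$ of highest degree in $w$ is $c\otimes w^N$. Hence the powers of $t$ are independent over $C$.

It remains to show that $C[t]$ is a left coideal. Put $C'=\rho^{-1}(H\otimes k[w])$. This is a left coideal because $(\id\otimes\rho)\Delta=(\Delta\otimes\id)\rho$, and it contains $C[t]$. Let $h\in C'$, and write $\rho(h)=\sum_{i\leq N}a_i\otimes w^i$. Coassociativity gives $\rho(a_N)=a_N\otimes1$, so $a_N\in C$. Then $\rho(h-a_Nt^N)$ has degree less than $N$ in $w$. By induction on $N$, we get $h\in C[t]$. Thus $C'=C[t]$.
\end{proof}

We can now prove Theorem \ref{A}.

\begin{theorem}\label{structure}
Let $H$ be a noetherian connected Hopf algebra. Then $H$ has a central left coideal subalgebra $C$, which is a polynomial algebra in finitely many variables, such that $\overline H=H/C^+H$ has a finite dimensional primitive space. Moreover $H\cong C\otimes\overline H$ as left $C$-modules and right $\overline H$-comodules.
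\end{theorem}

\begin{proof}
Consider the central left coideal subalgebras that are polynomial algebras in finitely many variables. The base field is one of them. By the ascending chain condition there is a maximal one, say $C$.

The quotient $\overline H$ is a noetherian connected Hopf algebra. If $P(\overline H)$ were infinite dimensional, Lemmas \ref{central} and \ref{lift} would produce a larger subalgebra $C[t]$ of the same kind. So $P(\overline H)$ is finite dimensional. The last assertion is Lemma \ref{masuoka} (3).
\end{proof}

The following proposition answers the question of the introduction in the cocommutative case.

\begin{proposition}\label{torsion}
A noetherian cocommutative connected Hopf algebra $H$ with $\dim P(H)<\infty$ is finite dimensional.
\end{proposition}

\begin{proof}
By noetherian induction, we may assume that every proper Hopf quotient of $H$ with a finite dimensional primitive space is finite dimensional. We may also assume that $H\neq k$, so that $P(H)\neq0$.

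Let $C=u(P(H))$, a finite dimensional Hopf subalgebra. By cocommutativity, the adjoint action of $H$ preserves $P(H)$. So $C^+H=P(H)H$ is a nonzero Hopf ideal. We use the notation of Lemma \ref{masuoka}.

For $z\in P(\overline H)$, put
\[
y=\gamma(z),\qquad \omega(z)=\Delta(y)-y\otimes1-1\otimes y .
\]
From $\rho(y)=y\otimes1+1\otimes z$ and $(\id\otimes\rho)\Delta=(\Delta\otimes\id)\rho$, we get $(\id\otimes\rho)\omega(z)=\omega(z)\otimes1$. Thus $\omega(z)\in H\otimes C$. By cocommutativity, $\omega(z)\in C\otimes C$.

If $\omega(z)=0$, then $y\in P(H)\subseteq C$, so $\rho(y)=y\otimes1$ and $z=0$. Hence the linear map $\omega$ embeds $P(\overline H)$ in the finite dimensional space $C\otimes C$. By the induction hypothesis $\overline H$ is finite dimensional, and therefore so is $H\cong C\otimes\overline H$.
\end{proof}

\begin{theorem}\label{cocommutative}
For a cocommutative connected Hopf algebra $H$, the following are equivalent:
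\begin{enumerate}
\item $H$ is noetherian;
\item $H$ is free of finite rank over a central Hopf subalgebra $C\cong k[t_1,\dots,t_d]$, for some $d\geq0$.
\end{enumerate}
In this case $\gkdim H=d$.
\end{theorem}

\begin{proof}
Assume (1), and take $C$ as in Theorem \ref{structure}. A left coideal of a cocommutative coalgebra is a subcoalgebra, so $C$ is a Hopf subalgebra. By Proposition \ref{torsion}, $\overline H$ is finite dimensional. This gives (2).

Conversely, a finite module over $k[t_1,\dots,t_d]$ is noetherian. A finite extension of this algebra has GK dimension $d$.
\end{proof}

\begin{corollary}
Let $k$ have characteristic $p>0$.
\begin{enumerate}
\item The enveloping algebra of a Lie algebra $\g$ is noetherian if and only if $\g$ is finite dimensional.
\item Every noetherian cocommutative connected Hopf algebra is affine, satisfies a polynomial identity, and is Artin--Schelter Gorenstein.
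\end{enumerate}
\end{corollary}

\begin{proof}
The forward implication in (1) is Theorem \ref{divided} (2) with $I=0$, and the converse is classical. The first two properties in (2) follow from Theorem \ref{cocommutative}. The third then follows from the theorem of Wu and Zhang \cite{WZ} that affine noetherian PI Hopf algebras are Artin--Schelter Gorenstein.
\end{proof}

\section{Proof of Proposition \ref{koszul}}

The characteristic is again arbitrary, and we return to the notation of Section 2. We shall move every homology class of a given weight into the part of the complex defined by one finite dimensional subspace of $\g$.

Put $T=R\otimes K(\g)$. It is a left $R$-module and a right $K(\g)$-module, graded by weight and by exterior degree. The operators $\delta$ and $\xi$ act on $T$, the latter by formula \eqref{xi}. They commute with each other and with $R$, and
\[
\Kos(A)=T/\xi T .
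\]
For $t\in T$, write $te_i$ for the result of multiplying the factor $R$ by $e_i$ on the right. The $D_i$ are derivations of $K(\g)$, so
\begin{equation}\label{leibniz}
\xi(tb)=\xi(t)\,b+\sum\nolimits_i(te_i)\,D_ib,\qquad t\in T,\ b\in K(\g).
\end{equation}

For a subspace $V\subseteq\g$, put $T(V)=R\otimes K(V)$. It is stable under $\delta$ and $\xi$. Define
\[
F_j(V)=T(V)\cdot K(\g)_{\leq j},
\]
where the subscript bounds the weight. Then $F_0(V)=T(V)$, and $F_j(V)\subseteq F_j(V')$ whenever $V\subseteq V'$. If $\g=V\oplus Y$, then
\begin{equation}\label{split}
T=\bigoplus_{i\geq0}T(V)\otimes K(Y)_i,\qquad F_j(V)=\bigoplus_{i\leq j}T(V)\otimes K(Y)_i ,
\end{equation}
and $\delta$ preserves each summand.

Fix a weight $w$. We call $t\in T_w$ a \emph{cycle} if $\delta t\in\xi T$. Two cycles are \emph{homologous} if their difference lies in $\delta T+\xi T$.

\begin{lemma}\label{descent}
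For every finite dimensional subspace $V\subseteq\g$ there is a finite dimensional subspace $V'\supseteq V$ with the following property. For each $j\geq1$, every cycle in $F_j(V)$ is homologous to a cycle in $F_{j-1}(V')$.
\end{lemma}

\begin{proof}
Let $N=T(V)_{\leq w}\cap\xi T$. This is a bigraded submodule of the finitely generated $R$-module $T(V)_{\leq w}$. Since $R$ is left noetherian, $N$ is finitely generated. Hence there is a finite dimensional subspace $V'\supseteq V$ with
\begin{equation}\label{choice}
N\subseteq\xi\,T(V').
\end{equation}
Choose a complement $Y$ of $V$, and a basis of $\g$ consisting of a basis of $V$ and an ordered basis $\{y_l\}$ of $Y$. Let $t\in F_j(V)$ be a cycle, and let $t_j$ be its component in $T(V)\otimes K(Y)_j$.

\emph{Step 1: $\delta t_j\in N\otimes K(Y)_j$.} The space $K(Y)_j$ has a basis of elements $y_J\,y^{(a)}$ with $|J|+|a|=j$, where $y_J$ is an exterior monomial. For such a pair $(J,a)$, define $\pi_{J,a}\colon T\to T$ as follows. First apply $D^a$. Then take the coefficient of $y_J$ with respect to $\Lambda\g=\Lambda V\otimes\Lambda Y$.

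The map $\pi_{J,a}$ commutes with $\xi$, because $\xi$ does not involve the exterior factor and commutes with $D^a$. Now let $u\in T(V)$ and $|J'|+|b|\leq j$. The element $\pi_{J,a}(u\,y_{J'}y^{(b)})$ vanishes unless $J'=J$ and $b\geq a$. These conditions force $b=a$, and the value is then $u$. So on $F_j(V)$, the map $\pi_{J,a}$ extracts the coefficient of $y_Jy^{(a)}$.

Since $\delta t\in F_j(V)\cap\xi T$, each of these coefficients of $\delta t$ lies in $T(V)\cap\xi T$. It has weight at most $w$, so it lies in $N$. The component of $\delta t$ in $T(V)\otimes K(Y)_j$ is $\delta t_j$, which proves Step 1.

\emph{Step 2: $t_j\in\delta T+N\otimes K(Y)_j$.} By Lemma \ref{acyclic}, the complex $K(Y)_j$ has a contracting homotopy $h$. Extend it to $T(V)\otimes K(Y)_j$ by
\[
h(u\otimes b)=(-1)^{|u|}u\otimes hb,
\]
where $|u|$ is the exterior degree. Then $\delta h+h\delta=1$, so $t_j=\delta(ht_j)+h(\delta t_j)$. By Step 1, the last term lies in $N\otimes K(Y)_j$.

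\emph{Step 3: $N\otimes K(Y)_j\subseteq\xi T+F_{j-1}(V')$.} Let $u\in N$ and $b\in K(Y)_j$. By \eqref{choice}, $u=\xi(u')$ for some $u'\in T(V')$. By \eqref{leibniz},
\[
ub=\xi(u'b)-\sum\nolimits_i(u'e_i)\,D_ib .
\]
Here $u'e_i\in T(V')$, and $D_ib$ has weight $j-1$. So the sum lies in $F_{j-1}(V')$.

Finally, $t-t_j\in F_{j-1}(V)\subseteq F_{j-1}(V')$. Steps 2 and 3 give $t\in\delta T+\xi T+F_{j-1}(V')$. Taking components of weight $w$, we obtain $t'\in F_{j-1}(V')$ of weight $w$ with $t-t'\in\delta T+\xi T$. Since $\delta$ commutes with $\xi$, the element $t'$ is again a cycle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{koszul}]
Put $V_0=0$. Given $V_i$, let $V_{i+1}$ be the subspace provided by Lemma \ref{descent}. These choices depend on $w$, but not on any particular cycle.

Every element of $T_w$ lies in $F_w(V_0)$. Applying the lemma $w$ times, we find that every cycle is homologous to a cycle in $F_0(V_w)=T(V_w)$. So the homology of $\Kos(A)_w$ is a quotient of a submodule of $R\otimes K(V_w)_w$. The latter is a free $R$-module of finite rank, and $R$ is left noetherian. This completes the proof.
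\end{proof}

\end{document}
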